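\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=\upshape(\arabic*)}

\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\F}{\mathrm F}
\DeclareMathOperator{\FV}{FV}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Adj}{Adj}
\DeclareMathOperator{\id}{id}

\title[Polynomial fillings of contracting full groups]{Polynomial filling functions of contracting full groups and simple overgroups of hyperbolic groups}
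\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Dehn functions, R\"over--Nekrashevych groups, rational similarity groups, simple groups, hyperbolic groups}
\subjclass[2020]{Primary 20F65; Secondary 20E32, 20F67, 20F69}

\begin{document}

\begin{abstract}
We show that full contracting rational similarity groups and their commutator subgroups have polynomial Dehn function and polynomial filling functions in all higher degrees. This covers the R\"over--Nekrashevych group of every contracting self-similar group, and we show that the degree of the Dehn function is unbounded on this class. As an application, every hyperbolic group embeds in a simple group of type $\F_\infty$ all of whose filling functions are polynomial.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{Dehn function} $\delta_G$ of a finitely presented group $G$ bounds the number of relators needed to contract a loop in the Cayley graph in terms of its length. If $G$ is of type $\F_\infty$, it has analogues in every dimension. The \emph{homotopical Dehn function} $\delta^k_G$ concerns fillings of $k$-spheres by balls, and the \emph{homological filling function} $\FV^k_G$ concerns fillings of integral $(k-1)$-cycles by $k$-chains, measured in the $\ell^1$-norm. The growth types of these functions are quasi-isometry invariants~\cite{AWP,Young}. We call a function \emph{polynomial} if it is bounded above by a polynomial, and we say that $G$ has \emph{polynomial fillings} if $G$ is of type $\F_\infty$ and the functions $\delta_G$ and $\FV_G^k$, $k\geq2$, are all polynomial. In that case $\delta_G^k$ is polynomial for every $k$ as well, see~\cite{Young}.

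Weis~\cite{Weis} recently obtained polynomial bounds in all degrees for the homological filling functions of the Higman--Thompson groups, and of the R\"over--Nekrashevych groups $V_d(G)$ of \emph{finite} self-similar groups $G$. He fills a cycle in the Stein--Farley cube complex and pushes the filling into a cocompact sublevel set. Finiteness of $G$ makes the action on this complex proper. The combination theorem of Sauer and Weis~\cite{SW} allows infinite stabilizers, but it requires them to have polynomial filling functions themselves.

This leaves out the self-similar groups that motivated the construction of $V_d(G)$, such as Grigorchuk's group and the iterated monodromy groups of expanding maps. These groups are \emph{contracting}, and typically they are not finitely presented. Nevertheless $V_d(G)$ is finitely presented, by work of R\"over~\cite{Rover} for Grigorchuk's group and of Nekrashevych~\cite{Nek} in general. Belk, Bleak, Matucci, and Zaremsky~\cite{BBMZ} extended this result to the larger class of \emph{full contracting rational similarity groups} (RSGs), whose definition we recall in Section~\ref{sec:pseudo}. The aim of this paper is to bound the filling functions of all of these groups.

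\begin{thmalpha}\label{thm:A}
Let $\Gamma$ be a full contracting RSG. Then every subgroup $H$ with $[\Gamma,\Gamma]\leq H\leq\Gamma$ has polynomial fillings.
\end{thmalpha}

The abelianization of $\Gamma$ can be infinite, so the statement about $H$ is not a formal consequence of the one about $\Gamma$. The proof takes no finiteness property as input. It therefore yields along the way that $\Gamma$ is of type $\F_\infty$, as asked in~\cite[Question~1.2]{BBMZ} and conjectured for $V_d(G)$ in~\cite{Nek}. Special cases of this qualitative statement are due to Matui~\cite{Matui}, Belk--Matucci~\cite{BM}, and Skipper--Zaremsky~\cite{SZ}.

Our first application concerns R\"over--Nekrashevych groups. Here we also show that Theorem~\ref{thm:A} cannot be improved to a bound of fixed degree.

\begin{thmalpha}\label{thm:B}\leavevmode
\begin{enumerate}
\item If $G$ is a contracting self-similar group acting on the rooted $d$-ary tree, then $V_d(G)$ and its commutator subgroup have polynomial fillings.
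\item For every $c\geq1$ there is such a group $G$ with $\delta_{V_d(G)}(n)\succcurlyeq n^{c+1}$.
\end{enumerate}
In particular, these groups $V_d(G)$ form infinitely many quasi-isometry classes.
\end{thmalpha}

Part (1) applies, for instance, to R\"over's simple group. Some hypothesis on $G$ is needed: Zaremsky~\cite{Zar} constructed finitely presented R\"over--Nekrashevych groups with at least exponential Dehn function.

Our second application is a quantitative Boone--Higman embedding. Every hyperbolic group embeds in a finitely presented simple group by~\cite{BBMZ}. The simple groups used there are twisted Brin--Thompson groups. They contain Brin's group $2V$, whose word problem is $\mathsf{coNP}$-complete~\cite{Birget}, so their Dehn functions are not polynomial unless $\mathsf{NP}=\mathsf{coNP}$. The recent preprints~\cite{OA1,OA2} embed every finitely generated group with decidable word problem in a simple group that is finitely presented, respectively of type $\F_\infty$. For the following groups we obtain simple overgroups with controlled geometry in every dimension.

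\begin{thmalpha}\label{thm:C}
Every hyperbolic group and every contracting self-similar group embeds in a simple group with polynomial fillings.
\end{thmalpha}

Our upper bounds do not give sharp exponents. In particular, we do not decide whether Thompson's group $V$ has quadratic Dehn function, or Euclidean higher Dehn functions as asked by Zaremsky (see the introduction of~\cite{Weis}).

\subsection*{Strategy of proof}
We replace the Stein--Farley complex by Rips-type complexes whose vertices are \emph{bases}, that is, partitions of a Cantor set into parametrized pieces. Remembering the parametrizations makes the action proper. The number of pieces, called the \emph{rank}, plays the role of the Morse function.

No CAT(0) geometry is available, so we first construct polynomial null-homotopies with no restriction on the rank. Contraction implies that nearby bases stay nearby when they are refined according to a common stopping rule. A divide-and-conquer argument then shows that polynomially many splittings bring all vertices of a connected complex close to one another.

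Next we lower the rank. As in~\cite{Weis}, we use a random order to make neighbouring vertices choose in the same way. Instead of one descending edge, we select many merges at once, by a local rule modelled on the ``random mate'' technique of parallel computing~\cite{MR}. One round shrinks the rank by a constant factor and increases the volume by a constant factor. For a complex of size $n$, it takes $O(\log n)$ rounds to reach rank $O(\log n)$. From there we can afford to descend one level at a time.

\subsection*{Structure}
Section~\ref{sec:prelim} introduces pseudogroups, bases, and a criterion for polynomial fillings. Section~\ref{sec:ambient} constructs the null-homotopies of unrestricted rank. Section~\ref{sec:push} pushes them down and proves Theorem~\ref{thm:A}. Theorems~\ref{thm:B} and~\ref{thm:C} are proved in Sections~\ref{sec:RN} and~\ref{sec:hyp}.

\section{Preliminaries}\label{sec:prelim}

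\subsection{Null-homotopies and filling functions}

The letters $K$ and $L$ denote finite simplicial complexes, and $\#K$ is the number of simplices of $K$. A \emph{subdivision} of $K$, of $K\times[0,1]$, or of the cone $CK$ is a piecewise linear triangulation in which each of the obvious cells is a subcomplex. If $f'$ is a simplicial map on a subdivision of $K$ and $\sigma$ is a simplex of $K$, then $f'(\sigma)$ denotes the set of images of all vertices lying in $\sigma$.

\begin{defn}
Let $f\colon K\to Y$ and $f'\colon K'\to Y$ be simplicial, where $K'$ subdivides $K$. A \emph{homotopy} from $f$ to $f'$ is a simplicial map on a subdivision of $K\times[0,1]$ that restricts to $(K,f)$ and $(K',f')$ at the two ends. A \emph{null-homotopy} of $f$ is a simplicial extension of $f$ to a subdivision of $CK$ in which $K$ is not subdivided. In both cases, the \emph{size} is the number of simplices of the domain, and the \emph{values} are the images of the vertices.
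\end{defn}

Two simplicial maps $f,f'$ as above are \emph{contiguous} if $f(\sigma)\cup f'(\sigma)$ spans a simplex for every simplex $\sigma$ of $K$.

\begin{lem}\label{lem:prism}
Let $\dim K\leq k$. The implied constants below depend only on $k$.
\begin{enumerate}
\item Contiguous maps $f\colon K\to Y$ and $f'\colon K'\to Y$ are joined by a homotopy of size $O(\#K\cdot\#K')$.
\item If consecutive maps among $f_0,\dots,f_m\colon K\to Y$ are contiguous, $m\geq1$, then $f_0$ and $f_m$ are joined by a homotopy of size $O(m\cdot\#K)$. If $f_m$ is constant, then $f_0$ has a null-homotopy of this size.
\end{enumerate}
All values of these homotopies are values of the given maps.
\end{lem}
\begin{proof}
By induction on $\dim\sigma$, triangulate $\sigma\times[0,1]$ as the cone over its boundary and send the apex to an element of $f(\sigma)$. This gives (1). If $K'=K$, each prism has boundedly many simplices. Stacking prisms and coning off the top gives (2).
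\end{proof}

For a finite symmetric subset $T\ni1$ of a group $H$, the \emph{Rips complex} $R_T(H)$ is the flag complex on $H$ in which $g$ and $h$ are joined if $g^{-1}h\in T$. The following criterion is standard.

\begin{lem}\label{lem:criterion}
Let $H$ be finitely generated. Suppose that for all $k$ and $T$ there are a finite set $T'\supseteq T$ and a polynomial $p$ such that every simplicial map $K\to R_T(H)$, with $K$ connected and $\dim K\leq k$, has a null-homotopy in $R_{T'}(H)$ of size at most $p(\#K)$. Then $H$ has polynomial fillings.
\end{lem}
\begin{proof}
The Rips complexes form a cocompact filtration of the full simplex on $H$, which is contractible and has finite stabilizers. Brown's criterion~\cite[Theorems~2.2 and~3.2]{Brown} shows that $H$ is of type $\F_\infty$. Taking $K$ to be a circle shows that $\delta_H$ is polynomial, since the triangles of $R_{T'}(H)$ have bounded area in a fixed finite presentation.

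Let $C_*$ be the cellular chain complex of a contractible free $H$-complex with cocompact skeleta, and let $D_*$ be the ordered chain complex of the full simplex on $H$. Choose equivariant chain maps $a\colon C_*\to D_*$ and $b\colon D_*\to C_*$ and an equivariant chain homotopy between $ba$ and the identity. In a fixed degree, $a$ and the homotopy are bounded, $a$ takes values in some $R_T(H)$, and $b$ is bounded on each $R_{T'}(H)$. If $z\in C_*$ is a cycle of positive degree, then $a(z)$ is a sum of at most $O(\|z\|)$ cycles, each of norm $O(\|z\|)$ and carried by a connected subcomplex with $O(\|z\|)$ simplices. A null-homotopy of size $N$ of such a subcomplex gives a filling of norm $O(N\|z\|)$. Applying $b$ and correcting by the chain homotopy gives a filling of $z$ of polynomial norm.
\end{proof}

\subsection{Contracting pseudogroups}\label{sec:pseudo}

Let $Q$ be a finite strongly connected directed graph in which every vertex has at least two outgoing edges. We call its vertices \emph{types}, denote their set by $Q^0$, and regard them as paths of length zero. Let $\Sigma$ be the Cantor set of infinite paths in $Q$. A finite path $\alpha$ with terminal vertex $t(\alpha)$ determines the \emph{cone} $\Sigma_\alpha$ of paths with prefix $\alpha$, which has type $t(\alpha)$, and the homeomorphism
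\[
\lambda_\alpha\colon\Sigma_{t(\alpha)}\to\Sigma_\alpha,\qquad \xi\mapsto\alpha\xi .
\]
If $\alpha$ has positive length, $\alpha^-$ denotes $\alpha$ without its last edge. Partial maps are composed on the largest possible domain.

\begin{defn}\label{def:pseudo}
A \emph{contracting pseudogroup} is a set $\G$ of homeomorphisms between clopen subsets of $\Sigma$ with the following properties.
\begin{enumerate}
\item $\G$ contains all $\lambda_\alpha$ and is closed under inverses and composition. It contains every homeomorphism between clopen sets that locally agrees with elements of $\G$.
\item There is a finite set $\mathcal N\subseteq\G$ such that, for every $f\in\G$ and every sufficiently long $\alpha$ with $\Sigma_\alpha$ in the domain of $f$, one has $f\lambda_\alpha=\lambda_\gamma\nu$ for a path $\gamma$ and a map $\nu\in\mathcal N$ from $\Sigma_{t(\alpha)}$ into $\Sigma_{t(\gamma)}$.
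\end{enumerate}
A \emph{space} is a non-empty compact open subset of $\Sigma\times\N$. We regard non-empty clopen subsets of $\Sigma$ as spaces. An \emph{isomorphism} of spaces is a homeomorphism that is locally of the form $(\xi,i)\mapsto(f(\xi),j)$ with $f\in\G$. The automorphism group $\Aut(E)$ of a space $E$ is called a \emph{contracting full group}.
\end{defn}

We recall the terminology of~\cite[Section~2]{BBMZ}, where the underlying graph is more general. The maps $\lambda_\beta\lambda_\alpha^{-1}$ with $t(\alpha)=t(\beta)$ are \emph{canonical similarities}. The \emph{local action} of a map $g$ at $\alpha$ is $\lambda_\gamma^{-1}g\lambda_\alpha$, where $\gamma$ is the longest common prefix of $g(\Sigma_\alpha)$. An \emph{RSG} is a group $\Gamma$ of homeomorphisms of a clopen set $E_0$ in an edge shift, each with finitely many local actions, such that every canonical similarity between cones properly contained in $E_0$ extends to an element of $\Gamma$. It is \emph{full} if it contains every homeomorphism of $E_0$ that locally agrees with its elements. It is \emph{contracting} if two conditions hold. First, all sufficiently long paths end in an induced subgraph, the \emph{core}, which is strongly connected and not a cycle. Second, a single finite set, the \emph{nucleus}, contains the local actions of each element at all sufficiently long paths.

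\begin{lem}\label{lem:RSG}
Every full contracting RSG is isomorphic to a contracting full group.
\end{lem}
\begin{proof}
No edge leaves the core. Let $Q^0$ be the set of vertices of the core with at least two outgoing edges, and let the edges of $Q$ be the non-trivial paths between such vertices that have no interior vertex in $Q^0$. Then $\Sigma$ is a clopen subset of the given shift. Let $\G$ consist of the homeomorphisms between clopen subsets of $\Sigma$ that are locally of the form $s_1gs_2$, with $g\in\Gamma$ and canonical similarities $s_1,s_2$. Canonical similarities between small cones in $E_0$ are restrictions of elements of $\Gamma$, so Definition~\ref{def:pseudo}(1) holds. The nucleus gives (2), since a longest common prefix ends at a vertex with at least two outgoing edges. Finally, $E_0$ is a finite disjoint union of cones with types in $Q^0$, so a piecewise canonical similarity maps it onto a space $E$. By fullness, this map conjugates $\Gamma$ onto $\Aut(E)$.
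\end{proof}

From now on we fix a contracting pseudogroup $\G$. It is countable by Definition~\ref{def:pseudo}(2). An automorphism is \emph{small} if it is supported in a proper clopen subset.

\begin{lem}\label{lem:classes}
Let $X$ and $Y$ be spaces.
\begin{enumerate}
\item There is a space $Z$ with $X\sqcup Z\cong Y$. The isomorphism classes of spaces form an abelian group under disjoint union.
\item Any two embeddings of $X$ in $Y$ with non-empty complement differ by an automorphism of $Y$.
\item $\Aut(Y)$ is generated by small elements, and every small element has a conjugate supported in any prescribed non-empty clopen set.
\end{enumerate}
\end{lem}
\begin{proof}
Ad (1). The space $X$ is a finite disjoint union of cones, and $Y$ contains arbitrarily many disjoint cones of every type. A commutative semigroup in which every equation $x+z=y$ has a solution is a group.

Ad (2). By cancellation, the two complements are isomorphic.

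Ad (3). Given $g\neq1$, choose a non-empty clopen set $U$ with $U\cap gU=\emptyset$ and $U\cup gU\neq Y$. Let $h$ be the involution that agrees with $g$ on $U$ and is supported in $U\cup gU$. Then $h$ and $hg$ are small. The second assertion follows from (1) and (2).
\end{proof}

\subsection{Bases and characters}

\begin{defn}
A \emph{chart} of type $v$ in a space $X$ is an isomorphism $u$ from $\Sigma_v$ onto a clopen subset $[u]\subseteq X$. Its \emph{descendants} are the charts $u\lambda_\alpha$ with $\alpha$ starting at $v$, and its \emph{children} are those with $|\alpha|=1$. A \emph{basis} of $X$ is a finite set $B$ of charts whose images partition $X$. Its \emph{rank} is $\rk B=|B|$, and its \emph{type vector} $\tau(B)\in\N_0^{Q^0}$ counts the charts of each type. \emph{Splitting} a chart of $B$ means replacing it by its children, and a \emph{refinement} of $B$ is the result of finitely many splittings.
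\end{defn}

The group $\Aut(X)$ acts on the bases of $X$ with finite stabilizers, and two bases lie in the same orbit exactly when they have the same type vector.

Until the end of Section~\ref{sec:push}, we fix a space $E$ and a surjective homomorphism $\chi\colon\Aut(E)\to\Z^b$, where $b\geq0$. We use the maximum norm on $\Z^b$. A reader interested only in $\Aut(E)$ itself may take $b=0$ and skip Lemmas~\ref{lem:char} and~\ref{lem:balance}.

\begin{lem}\label{lem:char}
There are surjective homomorphisms $\chi_X\colon\Aut(X)\to\Z^b$ with $\chi_E=\chi$, and an isomorphism-invariant function $\chi(B,B')\in\Z^b$ on pairs of bases of a common space, such that
\begin{enumerate}
\item $\chi(B,gB)=\chi_X(g)$ for every basis $B$ of $X$ and every $g\in\Aut(X)$;
\item $\chi(B_1\sqcup B_2,B_1'\sqcup B_2')=\chi(B_1,B_1')+\chi(B_2,B_2')$;
\item $\chi(B,B'')=\chi(B,B')+\chi(B',B'')$.
\end{enumerate}
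\end{lem}
\begin{proof}
Embed $X$ in $E$ with non-empty complement and put $\chi_X(g)=\chi(g\sqcup\id)$. By Lemma~\ref{lem:classes}(2), this does not depend on the embedding. Hence it is invariant under isomorphisms and additive under disjoint unions. By Lemma~\ref{lem:classes}(3), $\chi_X$ is surjective, and $\chi_E=\chi$ because the two agree on small elements.

Let $P$ be the commutative semigroup of isomorphism classes of pairs $(B,B')$ under disjoint union, and put $\partial(B,B')=\tau(B')-\tau(B)$. If $\partial(B,B')=0$, then $B'=gB$ for some $g$, and we define $\chi(B,B')$ by (1). This is well defined since stabilizers are finite, and it is additive on $\partial^{-1}(0)$. For $p=(B,B')$ write $\bar p=(B',B)$. We have
\begin{equation}\label{eq:torsion}
\chi(p+\bar p)=0,\qquad \chi\bigl((B,B')+(B',B'')+(B'',B)\bigr)=0,
\end{equation}
because in both cases $g$ can be taken to be a permutation of copies of one space.

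The image $\partial P$ is a subgroup of $\Z^{Q^0}$. Choose $p_1,\dots,p_l\in P$ whose images form a basis of it. For $p\in P$ there is a unique, possibly empty, sum $s(p)$ of elements $p_i$ and $\bar p_i$, never using both $p_i$ and $\bar p_i$, with $\partial(p+s(p))=0$. Put $\chi(p)=\chi(p+s(p))$. The sums $s(p)+s(p')$ and $s(p+p')$ differ by summands $p_i+\bar p_i$, so \eqref{eq:torsion} gives (2). Then (3) follows from (2) and \eqref{eq:torsion}.
\end{proof}

Fix an exhaustion $S_1\subseteq S_2\subseteq\cdots$ of $\G$ by finite sets closed under inversion, with $\lambda_\alpha\in S_1$ for $|\alpha|\leq1$.

\begin{defn}
Two bases $B,B'$ of $X$ are \emph{$r$-close} if the \emph{transition} $u^{-1}u'$ lies in $S_r$ whenever $u\in B$ and $u'\in B'$ have intersecting images. They are \emph{$r$-adjacent} if in addition $|B\triangle B'|\leq r$. We consider three flag complexes
\[
Y_r(X)\subseteq\Adj_r(X)\subseteq\Cl_r(X)
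\]
on the set of bases of $X$. Two bases are joined in $\Cl_r(X)$ if they are $r$-close, in $\Adj_r(X)$ if they are $r$-adjacent, and in $Y_r(X)$ if they are $r$-adjacent and $\chi(B,B')=0$. The \emph{rank} $\rk f$ of a map $f$ to one of these complexes is the largest rank of a value of $f$.
\end{defn}

All constants below may depend on $\G$, $E$, $\chi$, and the exhaustion. They never depend on the variable space $X$ or on the bases under consideration.

\begin{lem}\label{lem:basic}
Any two bases of $X$ are $r$-adjacent for some $r$, and each basis is $r$-close to only finitely many bases. For every $r$ there is $r'$ such that the following hold.
\begin{enumerate}
\item Two bases that are $r$-close (respectively $r$-adjacent) to a third one are $r'$-close (respectively $r'$-adjacent).
\item If $B,B'$ are $r$-close, then each chart of $B$ meets at most $r'$ charts of $B'$. In particular, $\rk B'\leq r'\rk B$.
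\item If $B,B'$ are $r$-adjacent, then $\|\chi(B,B')\|\leq r'$.
\end{enumerate}
\end{lem}
\begin{proof}
The first assertion is clear. The second holds because a chart $u'$ is the union of the maps $u\circ(u^{-1}u')$ with $u\in B$. In (1), each transition is a union of products of two elements of $S_r$. In (2), the transitions $u^{-1}u'$ with $u$ fixed have disjoint images and are therefore distinct. In (3), we may delete the common charts by Lemma~\ref{lem:char}. Up to isomorphism there are only finitely many $r$-close pairs of bases of rank at most $r$.
\end{proof}

We use Lemma~\ref{lem:basic}(1) without further comment.

\section{Polynomial contractions of complexes of bases}\label{sec:ambient}

We construct null-homotopies of polynomial size, first in $\Cl_r(X)$, then in $\Adj_r(X)$, and finally in $Y_r(X)$, each time at the cost of increasing $r$.

\subsection{Stopping families}

\begin{defn}
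A \emph{stopping family} in $X$ is a cover $\cS$ of $X$ by clopen sets that is closed under passing to clopen subsets. For a basis $B$, let $B_\cS$ be the refinement obtained by splitting charts whose image is not in $\cS$ until no such chart is left.
\end{defn}

The process terminates by compactness. The intersection of two stopping families $\cS,\cT$ is a stopping family, and $B_{\cS\cap\cT}=(B_\cS)_\cT\subseteq B_\cS\cup B_\cT$. The next lemma is where we use contraction. Its constants do not depend on $\cS$.

\begin{lem}\label{lem:stop}
There is $r_0$ with the following property. For every $r$ there are $r'$ and $c$ such that, for all $r$-close bases $B,B'$ and every stopping family $\cS$,
\begin{enumerate}
\item $B_\cS$ and $B'_\cS$ are $r'$-close;
\item they are $r_0$-close if every chart of $B'_\cS$ has the form $u'\lambda_\alpha$ with $u'\in B'$ and $|\alpha|\geq c$.
\end{enumerate}
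\end{lem}
\begin{proof}
Choose $c\geq1$ such that, for every $f\in S_r$, each cone of depth at least $c-1$ that meets the domain of $f$ is contained in it and satisfies Definition~\ref{def:pseudo}(2). Let $u\lambda_\beta\in B_\cS$ and $u'\lambda_\alpha\in B'_\cS$ have intersecting images, where $u\in B$ and $u'\in B'$. Their transition is $\lambda_\beta^{-1}f\lambda_\alpha$ with $f=u^{-1}u'\in S_r$. Both images belong to $\cS$, whereas the image of a chart that was split does not. Hence
\begin{equation}\label{eq:parents}
u'(\Sigma_{\alpha^-})\not\subseteq u(\Sigma_\beta)\ \text{ if }|\alpha|>0,\qquad
u(\Sigma_{\beta^-})\not\subseteq u'(\Sigma_\alpha)\ \text{ if }|\beta|>0.
\end{equation}
We will use that only finitely many cones meet a given clopen set without being contained in it.

Suppose that $|\alpha|\geq c$. Write $\alpha=\alpha^-e$ and $f\lambda_{\alpha^-}=\lambda_\gamma\nu$ with $\nu\in\mathcal N$. The cones $\Sigma_\beta$ and $\Sigma_\gamma$ intersect, and $\beta$ is not a prefix of $\gamma$ by the first part of \eqref{eq:parents}. Thus $\beta=\gamma\zeta$ with $|\zeta|>0$, and the transition equals $\lambda_\zeta^{-1}\nu\lambda_e$. By the second part of \eqref{eq:parents}, the cone $\Sigma_{\zeta^-}$ meets $\nu(\Sigma_e)$ but is not contained in it. So the transition lies in a finite set depending only on $\mathcal N$. This proves (2).

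Suppose that $|\alpha|<c$. There are finitely many possibilities for $f$ and $\alpha$. If $|\beta|>0$, then $\Sigma_{\beta^-}$ meets the image of $f\lambda_\alpha$ but is not contained in it. So there are finitely many possibilities for $\beta$, and (1) follows.
\end{proof}

\begin{lem}\label{lem:sync}
There are $r_1$ and $a$ such that for every $r$ there is $C$ with the following property. Let $B_0,\dots,B_n$, $n\geq1$, be bases of rank at most $m$ such that consecutive ones are $r$-close. Then there is a stopping family $\cS$ for which the bases $(B_i)_\cS$ are pairwise $r_1$-close and have rank at most $Cmn^a$.
\end{lem}
\begin{proof}
Choose $r_1$ such that bases that are $r_0$-close to a common basis are $r_1$-close. We begin with an observation. Suppose that some bases are all $s$-close to a basis $A$. Let $c$ be the constant of Lemma~\ref{lem:stop} for $s$, and let $\cT$ consist of the clopen subsets of the sets $[u\lambda_\alpha]$ with $u\in A$ and $|\alpha|=c$. Then $A_\cT$ consists of exactly these charts $u\lambda_\alpha$. By Lemmas~\ref{lem:stop}(2) and~\ref{lem:basic}(2), the $\cT$-refinements of our bases are pairwise $r_1$-close and have rank at most $D(s)\rk A$, for a constant $D(s)$.

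Repeating the last basis, we may assume $n=2^j$. We show by induction on $j$ that the ranks can be bounded by $M_j=(2D(s))^jD(r)m$, for a constant $s$ independent of $r$ and $j$. The observation settles the case $j=0$.

For $j>0$, let $\cS_1$ and $\cS_2$ be the families obtained for $B_0,\dots,B_{n/2}$ and $B_{n/2},\dots,B_n$. Put $\cS'=\cS_1\cap\cS_2$ and $A=(B_{n/2})_{\cS'}$, so that $\rk A\leq2M_{j-1}$. For $i\leq n/2$, the bases $(B_i)_{\cS'}$ and $A$ are the $\cS_2$-refinements of two $r_1$-close bases. By Lemma~\ref{lem:stop}(1), they are $s$-close, with $s$ depending only on $r_1$. The same holds for $i\geq n/2$. Apply the observation and take $\cS=\cS'\cap\cT$.
\end{proof}

\begin{lem}\label{lem:close}
For all $k$ and $r$ there are $r'$ and a polynomial $p$ with the following property. Every simplicial map $f\colon K\to\Cl_r(X)$, with $K$ connected and $\dim K\leq k$, has a null-homotopy in $\Cl_{r'}(X)$ of size and rank at most $p(\#K+\rk f)$ whose values are refinements of values of $f$.
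\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:sync} to a walk of length at most $2\#K$ through all vertices of $K$, and let $\cS$ be the resulting family. Choose a set $Z\subseteq X$ of polynomial cardinality that meets the image of every chart of every basis $f(y)_\cS$. For $0\leq t\leq|Z|$, let $\cS_t$ consist of the members of $\cS$ and the clopen sets containing at most $t$ points of $Z$, and put $f_t(y)=f(y)_{\cS_t}$. Then $f_{|Z|}=f$ and $f_0(y)=f(y)_\cS$, and $f_0(y)$ refines every $f_t(y)$.

Let $u\in f_t(y)$ with $[u]\notin\cS_{t-1}$. Then $[u]\notin\cS$, so $[u]$ contains exactly $t$ points of $Z$, and the image of each child of $u$ contains at least one. There are at least two children, so their images all lie in $\cS_{t-1}$. Hence $f_{t-1}(y)$ is $1$-close to $f_t(y)$. By Lemma~\ref{lem:stop}(1), the maps $f_t$ and $f_{t-1}$ are therefore simplicial and contiguous in $\Cl_{r'}(X)$, for some $r'\geq r_1$ depending only on $r$. The map $f_0$ is contiguous to the constant map at any of its values. Now apply Lemma~\ref{lem:prism}(2).
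\end{proof}

\subsection{From close bases to adjacent bases}

\begin{lem}\label{lem:sweep}
For every $r$ there is $r'$ with the following property. Let $A$ be a basis of rank $m$. To every basis $B$ that is $r$-close to $A$ one can assign bases $B=h_0(B),h_1(B),\dots,h_m(B)=A$ such that
\begin{enumerate}
\item $h_j(B)$ is $r'$-close to $A$;
\item $h_i(B)$ and $h_j(B')$ are $r'$-adjacent if $B,B'$ are $r$-adjacent and $|i-j|\leq1$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $A=\{a_1,\dots,a_m\}$. For $u\in B$, the set
\[
W_j(u)=u^{-1}\bigl([a_{j+1}]\cup\dots\cup[a_m]\bigr)
\]
is a union of images of elements of $S_r$, so it belongs to a fixed finite family of clopen sets. Let $D_j(u)$ be the set of charts $u\lambda_\alpha$ for which $\Sigma_\alpha$ is a maximal cone in $W_j(u)$, and put
\[
h_j(B)=\{a_1,\dots,a_j\}\cup\bigcup_{u\in B}D_j(u).
\]
The paths $\alpha$ that occur have bounded length. This gives (1) and a bound on $|D_j(u)|$. The set $D_j(u)$ depends only on $u$ and $j$, and it equals $D_{j-1}(u)$ unless $[u]$ meets $[a_j]$. Together with Lemma~\ref{lem:basic}(2), this gives (2).
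\end{proof}

\begin{cor}\label{cor:charbound}
For every $r$ there is $C$ such that $\|\chi(A,B)\|\leq C\rk B$ whenever $B$ is $r$-close to a refinement of $A$.
\end{cor}
\begin{proof}
Call the refinement $A'$. We can pass from $A$ to $A'$ by fewer than $\rk A'$ splittings, and from $A'$ to $B$ in $\rk A'$ steps by Lemma~\ref{lem:sweep}. Now use Lemmas~\ref{lem:char}(3) and~\ref{lem:basic}(2),(3).
\end{proof}

An error that is linear in the rank can be absorbed by changing each chart a bounded amount.

\begin{lem}\label{lem:balance}
For every $r$ there is $r'$ with the following property. Let $A$ be a basis of $X$. To every basis $B$ with $\|\chi(A,B)\|\leq r\rk B$ one can assign a basis $B^\circ$ of the same rank such that
\begin{enumerate}
\item $\chi(A,B^\circ)=0$, and $B^\circ=B$ if $\chi(A,B)=0$;
\item $r$-adjacent bases are sent to $r'$-adjacent bases.
\end{enumerate}
\end{lem}
\begin{proof}
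For each type $v$ and each $y\in\Z^b$ with $\|y\|\leq r$, choose $g_{v,y}\in\Aut(\Sigma_v)$ with $\chi_{\Sigma_v}(g_{v,y})=y$, taking $g_{v,0}=\id$. Fix a total order on all charts in $X$. Let $u_1<\dots<u_m$ be the charts of $B$, with types $v_1,\dots,v_m$, and let $x=\chi(B,A)$. Let $y_i\in\Z^b$ have $l$-th coordinate
\[
\operatorname{sgn}(x_l)\cdot\min\bigl\{r,\max\{0,|x_l|-r(i-1)\}\bigr\}.
\]
Then $\sum_i y_i=x$. Put $B^\circ=\{u_ig_{v_i,y_i}\mid 1\leq i\leq m\}$. Lemma~\ref{lem:char} gives $\chi(B,B^\circ)=x$, and hence (1).

The transitions between $B$ and $B^\circ$ lie in a fixed finite set. If $B$ is replaced by an $r$-adjacent basis, then $x$ changes by a bounded amount and the index $i$ of a common chart changes by at most $r$. So the $l$-th coordinate assigned to this chart can change only if $i$ is within bounded distance of $|x_l|/r$. This affects boundedly many charts, which proves (2).
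\end{proof}

\begin{prop}\label{prop:ambient}
For all $k$ and $r$ there are $r'$ and a polynomial $p$ such that, for every space $X$, every simplicial map $f\colon K\to Y_r(X)$ with $K$ connected and $\dim K\leq k$ has a null-homotopy in $Y_{r'}(X)$ of size and rank at most $p(\#K+\rk f)$.
\end{prop}
\begin{proof}
Let $F\colon L\to\Cl_{s_0}(X)$, with $s_0\geq r$, be the null-homotopy from Lemma~\ref{lem:close}. We keep $F$ on $K$ and on the vertices of $L$, and redefine it on the other simplices by induction on their dimension $j\leq k+1$.

Suppose that the $(j-1)$-skeleton has been subdivided and mapped to $\Adj_{s_{j-1}}(X)$ so that the values on each of its simplices $\sigma$ are $s_{j-1}$-close to the elements of $F(\sigma)$. Let $\sigma$ be a $j$-simplex not in $K$, and pick $A\in F(\sigma)$. The values on $\partial\sigma$ are $s$-close to $A$, for some $s\geq s_{j-1}$ depending only on $s_{j-1}$. Composing with the maps $h_i$ of Lemma~\ref{lem:sweep} and applying Lemma~\ref{lem:prism}(2), we obtain a null-homotopy of the map on $\partial\sigma$. We use it to define the map on $\sigma\cong C\partial\sigma$. This yields the inductive hypothesis in dimension $j$, with $s_j$ depending only on $s_{j-1}$. The number of simplices in $\sigma$ is $O(\rk F)$ times the number in $\partial\sigma$.

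We arrive at a null-homotopy of $f$ in $\Adj_{s_{k+1}}(X)$ of polynomial size. Its values are $s_{k+1}$-close to values of $F$, so its rank is polynomial. Since $K$ is connected, $\chi$ vanishes on all pairs of values of $f$. Fix one such value $A$. By Corollary~\ref{cor:charbound}, there is a constant $C$, depending only on $k$ and $r$, such that $\|\chi(A,B)\|\leq C\rk B$ for every value $B$ of the null-homotopy. Composing with the map $B\mapsto B^\circ$ of Lemma~\ref{lem:balance} completes the proof.
\end{proof}

\subsection{Rescaling}

The constructions of the next section increase the parameter $r$. In order to iterate them, we need to return to a fixed value of $r$ at bounded cost.

\begin{defn}
A \emph{$C$-modification} of a simplicial map $f\colon L\to Y_r(X)$ is a simplicial map $f'\colon L'\to Y_s(X)$ such that $L'$ is a subdivision of $L$ with at most $C$ simplices in each simplex of $L$, and $f$ and $f'$ are contiguous in $Y_C(X)$.
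\end{defn}

On each simplex of $L$, a $C$-modification raises the rank by at most $C$. A $C$-modification of a $C$-modification is a $C'$-modification, with $C'$ depending only on $C$.

\begin{cor}\label{cor:rescale}
For every $k\geq1$ there is $\rho_k$ with the following property. For every $r$ there is $C$ such that every simplicial map $f\colon L\to Y_r(X)$ with $\dim L\leq k$ has a $C$-modification with target $Y_{\rho_k}(X)$ that agrees with $f$ on the vertices of $L$.
\end{cor}
\begin{proof}
It suffices to bound the number of simplices into which each simplex is subdivided. Contiguity in some $Y_C(X)$ then follows from Lemma~\ref{lem:basic}(1).

Let $k=1$, and let $B\neq B'$ be joined in $Y_r(X)$. Set aside their common charts. What remains are two bases of rank at most $r$ of a smaller space, which we again call $B$ and $B'$. By Lemma~\ref{lem:sync}, they have $r_1$-close refinements whose ranks are bounded in terms of $r$. Join $B$ and $B'$ to these refinements by single splittings, and join the refinements by Lemma~\ref{lem:sweep}. The length of this path is bounded in terms of $r$. By Corollary~\ref{cor:charbound}, there is $s$ \emph{independent of $r$} such that consecutive vertices are $s$-adjacent and every vertex $B''$ satisfies $\|\chi(B,B'')\|\leq s\rk B''$. Apply Lemma~\ref{lem:balance} and restore the common charts.

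Let $k\geq2$, and apply the statement for $k-1$ to the $(k-1)$-skeleton. The boundary of a $k$-simplex is then a connected complex of bounded size mapped to $Y_{\rho_{k-1}}(X)$. If this map is constant, cone it off. Otherwise, set aside the charts common to all its values. We are left with a map of bounded rank to $Y_{\rho_{k-1}}(X')$ for a space $X'\subseteq X$. Proposition~\ref{prop:ambient} gives a null-homotopy of bounded size in $Y_{\rho_k}(X')$, where $\rho_k\geq\rho_{k-1}$ depends only on $k$ and $\rho_{k-1}$. Restoring the common charts, we obtain the map on the simplex.
\end{proof}

\section{Pushing down the rank}\label{sec:push}

In this section all bases are bases of $E$ unless stated otherwise, and $Y_r=Y_r(E)$.

\subsection{Merging blocks}

\begin{lem}\label{lem:rules}
There are integers $q\geq2$ and $m_0$, a number $0<\eta\leq1$, and a set $\cW$ of words of length $q$ in the alphabet $Q^0$ such that the following hold.
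\begin{enumerate}
\item For $w=v_1\cdots v_q\in\cW$, the space $\Sigma_{v_1}\sqcup\dots\sqcup\Sigma_{v_q}$ has a basis $M_w$ with $\rk M_w<q$ and $\chi(I_w,M_w)=0$, where $I_w$ consists of the $q$ inclusions.
\item For every basis $B$ of $E$ of rank $m\geq m_0$, there is $w\in\cW$ each of whose letters is the type of at least $\eta m$ charts of $B$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\kappa$ be the homomorphism from $\Z^{Q^0}$ to the group of Lemma~\ref{lem:classes}(1) that sends $v$ to the class of $\Sigma_v$. By Dickson's lemma, every subset of $\N_0^{Q^0}$ has finitely many coordinatewise minimal elements. Let $z_1,\dots,z_l$ be the minimal non-zero elements of $\N_0^{Q^0}\cap\ker\kappa$. The type vector of a basis of $E$ has the form $z+\sum_i n_iz_i$, where $n_i\in\N_0$ and $z$ is one of the finitely many minimal non-negative vectors that $\kappa$ sends to the class of $E$. Hence, for suitable $\eta$ and $m_0$, some $n_i$ is at least $\eta m$ whenever the rank is $m\geq m_0$.

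Let $|z_i|$ be the sum of the coordinates of $z_i$, and let $q$ be twice a common multiple of these numbers. For each $i$, put in $\cW$ a word $w$ whose letters are counted by $(q/|z_i|)z_i$. Then (2) holds. The space in (1) has class zero, so it has a basis with type vector $z_i$. Precomposing one of its charts with a suitable automorphism gives $M_w$.
\end{proof}

\begin{defn}
A \emph{block} of a basis $B$ is a $q$-tuple of distinct charts of $B$ whose types spell a word $w\in\cW$. \emph{Merging} the block means replacing it by the image of $M_w$ under the embedding defined by its charts. Two blocks, possibly of different bases, are \emph{disjoint} if they have no chart in common. For a set $\cF$ of pairwise disjoint blocks of $B$, we write $B/\cF$ for the result of merging all of them.
\end{defn}

We have $\chi(B,B/\cF)=0$ and $\rk(B/\cF)\leq\rk B-|\cF|$.

\begin{lem}\label{lem:merge}
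For every $r$ there is $r'$ such that $B/\cF$ and $B'/\cF'$ are $r'$-adjacent whenever $B,B'$ are $r$-adjacent and $|\cF\triangle\cF'|\leq r$.
\end{lem}
\begin{proof}
The transitions between $B$ and $B/\cF$ lie in a fixed finite set, which gives closeness. A chart of $B/\cF$ that is not in $B'/\cF'$ arises from merging a block in $\cF\setminus\cF'$, or lies in $B\setminus B'$, or belongs to a block in $\cF'\setminus\cF$. There are boundedly many such charts.
\end{proof}

\subsection{Probabilistic pushing}

\begin{lem}\label{lem:random}
There are $0<\varepsilon<1$ and $C$ with the following property. For every finite set $\mathcal B$ of bases, one can choose sets $\cF(B)$ of pairwise disjoint blocks of $B$, for $B\in\mathcal B$, such that
\begin{enumerate}
\item $|\cF(B)\triangle\cF(B')|\leq2|B\triangle B'|$;
\item $|\cF(B)|\geq\varepsilon\rk B$ whenever $\rk B\geq C\log(2|\mathcal B|)$.
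\end{enumerate}
\end{lem}
\begin{proof}
Give each chart occurring in $\mathcal B$ a uniformly distributed label in $[0,1]$ and a fair bit, all independent. For any set $D$ of these charts, list $D$ by increasing label. Let $\cF(D)$ be the set of runs of $q$ consecutive charts whose types spell a word in $\cW$ and whose bits spell $10\cdots0$. The condition on the bits makes these runs pairwise disjoint.

Ad (1). If a chart $u$ is added to $D$, a run can be created only if it contains $u$, and destroyed only if $u$ interrupts it. So at most one run is created and at most one is destroyed. Now pass from $B$ to $B'$ one chart at a time.

Ad (2). Let $B$ have rank $m\geq\max\{m_0,2q/\eta\}$, and choose $w$ as in Lemma~\ref{lem:rules}(2). A given set of $q$ consecutive positions spells $w$ and $10\cdots0$ with probability at least $(\eta/2)^q2^{-q}$. There are at least $m/2$ such sets. Thus the expectation of $|\cF(B)|$ is at least $2\varepsilon m$, where $\varepsilon=\frac14(\eta/4)^q$. Changing the label and the bit of one chart changes $|\cF(B)|$ by at most $2$. The bounded differences inequality~\cite{McD} gives
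\[
\mathbb P\bigl(|\cF(B)|<\varepsilon m\bigr)\leq\exp(-\varepsilon^2m/2).
\]
For large $C$ and $m\geq C\log(2|\mathcal B|)$, this is at most $1/(2|\mathcal B|)$. So with positive probability (2) holds for all $B\in\mathcal B$.
\end{proof}

Below logarithmic rank we use a slower procedure that involves no randomness. Each simplex makes its own choice of blocks, and we interpolate between these choices.

\begin{lem}\label{lem:onelevel}
For every $k\geq1$ there are $m_1$ and $C$ such that every simplicial map $f\colon L\to Y_{\rho_k}$ with $\dim L\leq k$ has a $C$-modification $f'$ with target $Y_{\rho_k}$ satisfying
\[
\rk(f'|_\sigma)\leq\max\{\rk(f|_\sigma)-1,\ m_1\}
\]
for every simplex $\sigma$ of $L$.
\end{lem}
\begin{proof}
Write $\rho=\rho_k$, and let $t$ be a positive integer to be fixed below. For every simplex $\sigma$, pick $B_\sigma\in f(\sigma)$. Call $\sigma$ \emph{high} if
\[
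\rk B_\sigma\geq m(t):=\max\{m_0,2^{k+1}qt/\eta\}.
\]
By induction on the dimension, choose for each high $\sigma$ a list of $t$ pairwise disjoint blocks of $B_\sigma$ that are also disjoint from the blocks chosen for the proper faces of $\sigma$. This is possible by Lemma~\ref{lem:rules}(2), since the faces use at most $(2^{k+1}-2)qt$ charts.

For a point $y$ of $L$, let $x_\sigma(y)$ be its coordinates in the first barycentric subdivision. The simplices $\sigma$ with $x_\sigma(y)>0$ form a chain. Denote its largest element by $\sigma(y)$. Let $L'$ be a further iterated barycentric subdivision such that each $x_\sigma$ varies by at most $1/t$ on each simplex of $L'$. The number of iterations depends only on $k$ and $t$. For a vertex $y$ of $L'$, take the first $\lfloor tx_\sigma(y)\rfloor$ blocks from the list of each high $\sigma$, and let $\cF_y$ consist of those among them that are blocks of $B_{\sigma(y)}$. Put
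\[
g(y)=B_{\sigma(y)}/\cF_y.
\]

Let $y,y'$ be adjacent in $L'$. They lie in a simplex of the first barycentric subdivision, that is, in a chain of at most $k+1$ simplices. The blocks listed for this chain are pairwise disjoint, and $B_{\sigma(y)}$ and $B_{\sigma(y')}$ are $\rho$-adjacent. So at most $\rho$ of these blocks are contained in only one of the two bases, and $|\cF_y\triangle\cF_{y'}|\leq k+1+\rho$. By Lemma~\ref{lem:merge}, $g$ is a simplicial map to $Y_r$, with $r$ \emph{independent of $t$}. Corollary~\ref{cor:rescale} gives a $C'$-modification $f'$ of $g$ with target $Y_\rho$, where the integer $C'$ is independent of $t$ as well.

Now put $t=(k+1)(C'+\rho+1)$ and $m_1=m(t)+\rho+C'$. For each vertex $y$ of $L'$ there is a face $\sigma$ of $\sigma(y)$ with $x_\sigma(y)\geq1/(k+1)$. If $\sigma$ is high, then at least $C'+\rho+1$ of its blocks were taken, and at most $\rho$ of them are not blocks of $B_{\sigma(y)}$. Hence $\rk g(y)\leq\rk B_{\sigma(y)}-C'-1$. If $\sigma$ is not high, then $\rk g(y)\leq m(t)+\rho$. This proves the rank estimate for $f'$. Finally, $|\cF_y|\leq t$ for all $y$, so $f'$ is a $C$-modification of $f$ with $C$ depending only on $k$.
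\end{proof}

\subsection{Pushing null-homotopies into a sublevel set}

\begin{prop}\label{prop:push}
For all $k$, $r$, and $m$ there are $r'$, $m'$, and a polynomial $p$ such that every simplicial map $f\colon K\to Y_r$, with $K$ connected, $\dim K\leq k$, and $\rk f\leq m$, has a null-homotopy in $Y_{r'}$ of rank at most $m'$ and size at most $p(\#K)$.
\end{prop}
\begin{proof}
Put $n=\#K+1$ and $\rho=\rho_{k+1}$. All constants depend only on $k$, $r$, and $m$. In each of two steps we construct maps $F_j\colon L_j\to Y_\rho$ on successive subdivisions of $CK$, and we denote by $f_j$ the restriction of $F_j$ to the subdivided copy of $K$. Homotopies from $f$ to $f_0$ and from each $f_j$ to $f_{j+1}$, glued to the last map $F_J$, form a null-homotopy of $f$.

\emph{Step 1: logarithmic rank.} Apply Corollary~\ref{cor:rescale} to the null-homotopy of Proposition~\ref{prop:ambient}. This gives $F_0$, with size and rank at most $n^a$ for a constant $a$. Given $F_j$, apply Lemma~\ref{lem:random} to its set of values and compose $F_j$ with $B\mapsto B/\cF(B)$. By Lemma~\ref{lem:merge}, the result is a simplicial map to $Y_s$, with $s$ depending only on $\rho$. Apply Corollary~\ref{cor:rescale} to obtain $F_{j+1}$. For a constant $C$ we then have
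\begin{gather*}
\#L_{j+1}\leq C\,\#L_j,\qquad \rk f_{j+1}\leq\rk f_j+C,\\
\rk F_{j+1}\leq(1-\varepsilon)\rk F_j+C\log(2\#L_j)+C.
\end{gather*}
Let $J=\lceil a\varepsilon^{-1}\log n\rceil$. Then $\#L_J\leq C^Jn^a$ is polynomial in $n$, and
\[
\rk F_J\leq(1-\varepsilon)^Jn^a+\varepsilon^{-1}\bigl(C\log(2\#L_J)+C\bigr)=O(\log n).
\]
Since $\rk f_0$ is bounded, we also have $\rk f_j=O(\log n)$ for $j\leq J$.

To join $f_j$ to $f_{j+1}$, order all blocks, and let $\cF_i(B)$ consist of the first $i$ blocks of $\cF(B)$, or of all of them if there are fewer. Then
\[
|\cF_i(B)\triangle\cF_i(B')|\leq2|\cF(B)\triangle\cF(B')|.
\]
By Lemma~\ref{lem:merge}, the compositions of $f_j$ with $B\mapsto B/\cF_i(B)$, for $0\leq i\leq\rk f_j$, are consecutively contiguous in a fixed $Y_{s'}$. After enlarging $s'$, the last of them is contiguous to $f_{j+1}$, and $f$ is contiguous to $f_0$. Lemma~\ref{lem:prism} supplies the required homotopies. Thus $f$ has a null-homotopy in $Y_{s'}$ of polynomial size and rank $O(\log n)$.

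\emph{Step 2: bounded rank.} Apply Corollary~\ref{cor:rescale} to the null-homotopy from Step~1, and call the result $F_0$ again. Then $\rk F_0=O(\log n)$, while $\rk f_0$ is bounded. Obtain $F_{j+1}$ from $F_j$ by Lemma~\ref{lem:onelevel}. After $J=\rk F_0$ rounds we have $\rk F_J\leq m_1$, and the size has grown by a factor $C^J$, which is polynomial in $n$. The estimate in Lemma~\ref{lem:onelevel} holds simplex by simplex, so $\rk f_j\leq\max\{\rk f_0,m_1\}$ for all $j$. Consecutive maps among $f,f_0,\dots,f_J$ are contiguous in a fixed $Y_{r'}$. Lemma~\ref{lem:prism}(1) joins them by homotopies of polynomial size and bounded rank.
\end{proof}

\begin{thm}\label{thm:main}
Let $\Gamma=\Aut(E)$ be a contracting full group. Every subgroup of $\Gamma$ containing $[\Gamma,\Gamma]$ has polynomial fillings.
\end{thm}
\begin{proof}
First let $H=\ker\chi$. Fix a basis $B_0$, and let $Y_{r,m}$ be the full subcomplex of $Y_r$ on the bases $B$ with $\chi(B_0,B)=0$ and $\rk B\leq m$. By Lemma~\ref{lem:char}, the group $H$ acts on $Y_{r,m}$, and vertices with the same type vector lie in one $H$-orbit. So there are finitely many orbits of vertices. The stabilizers are finite, and $Y_{r,m}$ is locally finite by Lemma~\ref{lem:basic}.

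Choose representatives for the $H$-orbits of bases, including $B_0$. For each basis $B$, choose $\pi(B)\in H$ carrying its representative to $B$. By the preceding paragraph, $\pi$ maps each $Y_{r,m}$ simplicially to some $R_T(H)$. Conversely, the orbit map $o(g)=gB_0$ maps each $R_T(H)$ simplicially to some $Y_{r,\rk B_0}$. Moreover, $g^{-1}\pi(o(g))$ always lies in the finite stabilizer of $B_0$.

Let $g\in H$. The bases $B_0$ and $gB_0$ span a simplex in some $Y_r$, so Corollary~\ref{cor:rescale} joins them by a path in $Y_{\rho_1}$. Apply Lemma~\ref{lem:onelevel} with $k=1$ until the path has rank at most $m_1$. During this process, its endpoints move along edges of $Y_C$ and keep rank at most $m=\max\{\rk B_0,m_1\}$. So $B_0$ and $gB_0$ are connected in $Y_{s,m}$, where $s=\max\{C,\rho_1\}$ and $m$ do not depend on $g$. Applying $\pi$ shows that $H$ is finitely generated.

Let $f\colon K\to R_T(H)$ be as in Lemma~\ref{lem:criterion}. Proposition~\ref{prop:push} gives a null-homotopy of $of$ of polynomial size in a fixed $Y_{r',m'}$. Its composition with $\pi$ is a null-homotopy of $\pi of$ in a fixed $R_{T'}(H)$. After enlarging $T'$, the maps $\pi of$ and $f$ are contiguous. Hence $H$ has polynomial fillings by Lemmas~\ref{lem:prism} and~\ref{lem:criterion}.

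This holds for every $\chi$, and the case $b=0$ shows that $\Gamma$ is finitely generated. An arbitrary subgroup $H\geq[\Gamma,\Gamma]$ therefore has finite index in the kernel of the map from $\Gamma$ onto the largest torsion-free quotient of $\Gamma/H$. Polynomial fillings pass to subgroups of finite index.
\end{proof}

Theorem~\ref{thm:A} follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:RSG}.

\section{Application to R\"over--Nekrashevych groups}\label{sec:RN}

Let $Q$ have one vertex and $d\geq2$ loops, so that $\Sigma=\{1,\dots,d\}^\N$. A group $G$ of automorphisms of the rooted $d$-ary tree is \emph{self-similar} if, for every $g\in G$ and every word $\alpha$, one has $g\lambda_\alpha=\lambda_{g(\alpha)}g|_\alpha$ with $g|_\alpha\in G$. It is \emph{contracting} if there is a finite set that contains $g|_\alpha$ for each $g$ and all sufficiently long $\alpha$. The group $V_d(G)$ consists of the homeomorphisms of $\Sigma$ that are locally of the form $\lambda_\beta g\lambda_\alpha^{-1}$ with $g\in G$.

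\begin{proof}[Proof of Theorem~\ref{thm:B}(1)]
The homeomorphisms between clopen sets that are locally of this form constitute a contracting pseudogroup, and $V_d(G)=\Aut(\Sigma)$. Apply Theorem~\ref{thm:main}.
\end{proof}

For the lower bound, fix $c\geq1$. Let $N_c$ be the nilpotent group of maps
\[
(a,P)\colon\Q^2\to\Q^2,\qquad(x,y)\mapsto(x+a,\ y+P(x)),
\]
where $a\in\Q$ and $P\in\Q[x]$ has degree less than $c$. It is normalized by the dilation $\omega_c(x,y)=(2x,2^cy)$, and
\[
\phi(a,P):=\omega_c\,(a,P)\,\omega_c^{-1}=\bigl(2a,\ 2^cP(x/2)\bigr).
\]
Put $A_c=N_c\rtimes\langle\omega_c\rangle$. Let $G\leq N_c$ be the subgroup defined by $a\in\Z$ and $P\in\Z[x]$. Then $\phi(G)$ is a subgroup of $G$ of index
\[
d=2^{1+c(c+1)/2}\geq2^{c+1}.
\]
Choose left coset representatives $t_1,\dots,t_d$ and put $\ell_i=t_i\omega_c\in A_c$. For $g\in G$ and each $i$, there are unique $j$ and $h\in G$ with
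\begin{equation}\label{eq:recursion}
g\ell_i=\ell_jh,\qquad\text{that is,}\qquad h=\phi^{-1}(t_j^{-1}gt_i).
\end{equation}
The rule $g(i\xi)=jh(\xi)$ defines the usual self-similar action associated with $\phi$.

\begin{lem}
This action of $G$ is faithful and contracting.
\end{lem}
\begin{proof}
The action on words of length $n$ is the action on $G/\phi^n(G)$, and $\bigcap_n\phi^n(G)$ is trivial. Let $g=(a,P)$, and let $P_l$ be the coefficient of $x^l$. Passing from $g$ to $h$ in \eqref{eq:recursion} replaces $a$ by $a/2+O(1)$. After sufficiently many steps, $|a|$ is therefore bounded independently of $g$. From then on, each step replaces $|P_l|$ by at most $|P_l|/2+O(1+\sum_{l'>l}|P_{l'}|)$. By descending induction on $l$, all coefficients are eventually bounded independently of $g$.
\end{proof}

The next proof is an averaged form of the central extension method for bounding Dehn functions from below, see~\cite{BMS}.

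\begin{proof}[Proof of Theorem~\ref{thm:B}(2)]
Let $\Gamma=V_d(G)$. For a word $\alpha=i_1\cdots i_n$, put $\ell_\alpha=\ell_{i_1}\cdots\ell_{i_n}$. If $\gamma\in\Gamma$ agrees with $\lambda_\beta g\lambda_\alpha^{-1}$ on a cone $\Sigma_\alpha$ containing $\xi$, define
\[
D(\gamma,\xi)=\ell_\beta\, g\,\ell_\alpha^{-1}\in A_c,\qquad e(\gamma,\xi)=|\beta|-|\alpha|.
\]
Here $\gamma$ and $\alpha$ determine $\beta$ and $g$, and \eqref{eq:recursion} shows that lengthening $\alpha$ changes nothing. So $D$ is well defined and locally constant in $\xi$, and it satisfies the cocycle identity $D(\gamma\gamma',\xi)=D(\gamma,\gamma'\xi)D(\gamma',\xi)$. With respect to the uniform Bernoulli measure on $\Sigma$, we have
\begin{equation}\label{eq:jacobian}
\int_\Sigma d^{-e(\gamma,\xi)}\,\mathrm d\xi=1,
\end{equation}
since the cone $\Sigma_\alpha$ contributes the measure of its image $\Sigma_\beta$.

Differentiating $P$ and sending $\omega_{c+1}$ to $\omega_c$ defines a surjection $A_{c+1}\to A_c$. Its kernel is the group $\Q$ of vertical translations. This kernel is central in $N_{c+1}$, and $\omega_{c+1}$ acts on it by multiplication by $2^{c+1}$. Choose a finite presentation of $\Gamma$ whose generators include $s=(1,0)$ and $u=(0,x^{c-1})$. For each generator, lift $D$ to a locally constant function with values in $A_{c+1}$, using the constant lifts $(1,0)$ and $(0,x^c/c)$ for $s$ and $u$. The cocycle identity extends these lifts to a cocycle $\widetilde D$ of the free group on the generators.

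If a word $w$ represents the identity of $\Gamma$, then $\widetilde D(w,\xi)\in\Q$. The quantity
\[
I(w)=\int_\Sigma\widetilde D(w,\xi)\,\mathrm d\xi
\]
is additive on such words. For an arbitrary word $v$, the cocycle identity gives
\[
\widetilde D(v^{-1}wv,\xi)=2^{-(c+1)e(v,\xi)}\,\widetilde D(w,v\xi).
\]
Since $2^{c+1}\leq d$, the factor on the right is at most $1+d^{-e(v,\xi)}$. By \eqref{eq:jacobian},
\[
|I(v^{-1}wv)|\leq2\max_\xi|\widetilde D(w,\xi)|.
\]
Applying this to the finitely many relators, we find a constant $C$ such that $|I(w)|\leq C\operatorname{Area}(w)$ for every word $w$ representing the identity.

Define $w_0=u^n$ and $w_{i+1}=s^{-n}w_is^nw_i^{-1}$. The word $w_c$ has length $O(n)$. Each step of the recursion replaces a polynomial $P(x)$ by $P(x+n)-P(x)$. Hence $w_c$ is trivial in $G$, whereas
\[
\widetilde D(w_c,\xi)=(c-1)!\,n^{c+1}
\]
for every $\xi$. Therefore $\operatorname{Area}(w_c)\geq n^{c+1}/C$.
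\end{proof}

The Dehn functions of these groups are polynomial by part (1), and no single polynomial degree bounds all of them by part (2). This gives the last assertion of Theorem~\ref{thm:B}.

\section{Application to hyperbolic groups}\label{sec:hyp}

It remains to pass from a contracting full group to a simple group. The first part of the next lemma is well known in closely related settings, see~\cite[Section~4]{Matui}. We include the commutator argument, which goes back to Higman~\cite{Higman}.

\begin{lem}\label{lem:simple}
Let $\Gamma=\Aut(E)$ be a contracting full group and $\Gamma'=[\Gamma,\Gamma]$. Then
\begin{enumerate}
\item $\Gamma'$ is simple;
\item $\Gamma$ embeds in $\Gamma'$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma~\ref{lem:classes}(3), the elements supported in any given non-empty clopen set represent all classes in $\Gamma/\Gamma'$.

Ad (1). Let $N$ be a normal subgroup of $\Gamma'$ containing an element $n\neq1$. Choose disjoint non-empty clopen sets $W_0,W_1,W_2$ whose union $W$ satisfies $nW\cap W=\emptyset$. Let $g_1,g_2\in\Gamma$ be supported in a common proper clopen set $U$. We claim that $[g_1,g_2]\in N$. By Lemma~\ref{lem:classes}, some $h\in\Gamma$ maps $U$ into $W_0$. Precomposing $h$ with an element supported outside $U$, we can arrange that $h\in\Gamma'$. So we may assume $U\subseteq W_0$. Multiplying $g_i$ by an element supported in $W_i$ does not change the commutator, so we may instead assume that $g_1,g_2$ lie in $\Gamma'$ and are supported in $W$. Then $[g_1,g_2]=[[g_1,n],g_2]\in N$, as claimed.

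The commutators in the claim generate a normal subgroup $M\leq N$ of $\Gamma$, and it suffices to show that $\Gamma/M$ is abelian. Fix a non-atomic Borel probability measure on $E$, and call an element \emph{thin} if it is supported in a clopen set of measure less than $1/2$. Any two thin elements commute modulo $M$. An involution that exchanges two disjoint clopen sets and fixes their complement is a product of thin involutions. Every small element is conjugate to a thin element by such an involution. So the thin elements generate $\Gamma$.

Ad (2). The group $\Gamma/\Gamma'$ is finitely generated by Theorem~\ref{thm:main}. Let $t$ be the order of its torsion subgroup, and let $(\chi_1,\dots,\chi_b)\colon\Gamma\to\Z^b$ be the map onto its largest torsion-free quotient. Let $a_1,\dots,a_b\in\Gamma$ lift the standard basis. Embed $t+b$ disjoint copies of $E$ in $E$ with non-empty complement. Let $\iota(g)$ act as $g$ on each of the first $t$ copies, as $a_i^{-t\chi_i(g)}$ on the $(t+i)$-th copy, and trivially elsewhere. Then $\iota\colon\Gamma\to\Gamma$ is an injective homomorphism. By Lemma~\ref{lem:classes}(2), all the copies induce the same endomorphism of $\Gamma/\Gamma'$. The class of $\iota(g)$ is the image under this endomorphism of
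\[
t\Bigl([g]-\sum_{i=1}^b\chi_i(g)[a_i]\Bigr)=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Every hyperbolic group embeds in a full contracting RSG by~\cite[Theorem~E]{BBMZ}, and hence in a contracting full group $\Gamma$ by Lemma~\ref{lem:RSG}. A contracting self-similar group $G$ embeds in the contracting full group $\Gamma=V_d(G)$. In both cases, $\Gamma$ embeds in $[\Gamma,\Gamma]$, which is simple by Lemma~\ref{lem:simple} and has polynomial fillings by Theorem~\ref{thm:main}.
\end{proof}

\end{document}
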